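# The intersection theory of the $(r,s)$ Airy structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $(r,s)$ Airy structures are the basic $\mathcal W(\mathfrak{gl}_r)$ Airy structures and the local models of the Bouchard–Eynard topological recursion. They exist when $r\equiv\pm1 \pmod s$, but their enumerative meaning was known only for $s=r\pm1$. We settle all remaining cases. The partition function is the descendant potential of an explicit cohomological field theory, which comes from a Landau–Ginzburg model with three fields of weights $\frac1r(1,-1,s)$.

## 1. Introduction

### 1.1 The problem and previous results

The $(r,s)$ spectral curve is
$$x=z^r,\qquad y=z^{s-r},\qquad \omega_{0,1}=-y\,dx,\qquad \omega_{0,2}=\frac{dz_1dz_2}{(z_1-z_2)^2},$$
with $r\ge2$ and $1\le s\le r+1$ coprime. Borot, Bouchard, Chidambaram, Creutzig and Noshchenko [BBCCN] proved that the Bouchard–Eynard recursion [BE] gives symmetric correlators $\omega^{r,s}_{g,n}$ exactly when $r\equiv\pm1\pmod s$. The correlators then encode the partition function of a $\mathcal W(\mathfrak{gl}_r)$ Airy structure.

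These structures are the building blocks of the multi-cycle Airy structures of Bouchard–Mastel [BM] and Borot–Kramer–Schüler [BKS]. Both papers ask for enumerative interpretations. Even for a single cycle, only two cases were known.

* For $s=r+1$, the correlators compute descendant integrals of Witten's $r$-spin class [Wi, FSZ, CCGG].
* For $s=r-1$, they compute those of the Theta class, by Chidambaram, Garcia-Failde and Giacchetto [CGG]. The case $r=2$ was Norbury's conjecture [No].

The remaining cases are stated as an open problem in [BBKN] and [BCGS], and the question goes back to [BBCCN]. The closest result is due to Bouchard, Chidambaram, Giacchetto and Shadrin [BCGS]; see also [BBD]. They show that the top degree $\Theta^{r,s}$ of a Chiodo class is governed by a *different* recursion, which disagrees with that of Bouchard and Eynard for $s<r-1$. They write that the geometric meaning of the latter "remains a mystery".

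### 1.2 The class

Fix $1\le s\le r-1$ with $r=as+\epsilon$ and $\epsilon=\pm1$. If $s\le2$, take $\epsilon=1$. For labels $q_1,\dots,q_n\in\{1,\dots,r-1\}$, define $k_i\in\{1,\dots,r-1\}$ by $sk_i\equiv q_i \pmod r$.

Let $\overline{\mathcal M}^{1/r}_{g,\mathbf q}$ be the stack of stable twisted curves with a line bundle $N$ and an isomorphism $N^r\cong\omega_{\log}(-\sum k_ip_i)$ [Ch1]. When it is nonempty, its projection $p$ to $\overline{\mathcal M}_{g,n}$ has degree $r^{2g-1}$. On the universal curve put
$$A=N,\qquad B=N^{-1}\Big(-\sum p_i\Big),\qquad C=N^s\Big(\sum\lfloor sk_i/r\rfloor p_i\Big).$$
Assign weights
$$(\lambda_A,\lambda_B,\lambda_C)=\begin{cases}(-a,\ a(r+1),\ 1)&\epsilon=1,\\ (1,\ a(r-s),\ s-r)&\epsilon=-1,\end{cases}$$
and define
$$\mathcal C(t)=\prod_{L=A,B,C}\ \sum_{j\ge0}(\lambda_Lt)^{-\chi(L)-j}\,c_j(-R\pi_*L),\qquad c^{r,s}_{g,\mathbf q}=(-1)^{\chi(A)}\,[t^0]\,\mathcal C(t).$$
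By Riemann–Roch, $c^{r,s}_{g,\mathbf q}$ has complex degree
$$\mathfrak d=3g-3+n-\frac{s(2g-2+n)-\sum q_i}{r}.$$
Chiodo's formula [Ch2] expresses its pushforward in tautological classes.

### 1.3 Results

Let $V$ have basis $v_1,\dots,v_{r-1}$ and pairing $\eta(v_q,v_{q'})=\delta_{q+q',r}$. Throughout, $n\ge1$ and cohomology has complex coefficients.

**Theorem 1.**

(a) $\mathcal C(t)$ is a polynomial in $t$.

(b) The classes $\Omega_{g,n}(v_{q_1},\dots,v_{q_n})=r^{1-g}p_*c^{r,s}_{g,\mathbf q}$ form a cohomological field theory (CohFT) on $(V,\eta)$, and $\Omega_{g,n+1}(\dots,v_s)=-\frac1r\psi_{n+1}\pi^*\Omega_{g,n}(\dots)$.

(c) For all $2g-2+n>0$,
$$\omega^{r,s}_{g,n}=\sum_{\mathbf q,\boldsymbol\ell}\ \int_{\overline{\mathcal M}^{1/r}_{g,\mathbf q}}c^{r,s}_{g,\mathbf q}\prod_{i=1}^n\psi_i^{\ell_i}\ \cdot\ \prod_{i=1}^n d\Big(-\frac{d}{dx(z_i)}\Big)^{\ell_i}z_i^{-q_i}.$$

**Corollary 2.** The descendant potential
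$$\exp\sum_{g,n,\mathbf q,\boldsymbol\ell}\frac{\hbar^{2g-2+n}}{n!}\int c^{r,s}_{g,\mathbf q}\prod_i\Big(-\frac{q_i(q_i+r)\cdots(q_i+r\ell_i)}{r^{\ell_i}}\,\psi_i^{\ell_i}\,t_{q_i+r\ell_i}\Big)$$
is the partition function of the $(r,s)$ Airy structure, with dilaton shift normalized by $\omega_{0,1}$ above. It is a tau function of the $r$-KdV hierarchy.

For $s=r-1$, the bundles $A$ and $C$ are Serre dual and their factors cancel, so we recover the theorem of [CGG]. For $s\le r-2$ the theorem is new. It includes $s=1$ for every $r$, the local model of the main family in [BM]. We do not treat the multi-cycle structures themselves.

As a check, direct computation from the definition gives $\int c^{r,s}_{0,(q_1,q_2,q_3)}=\epsilon a/r$ when $q_1+q_2+q_3=s$, and $\int c^{r,s}_{1,(s)}=-(r^2-1)/(24rs)$. These agree with the known $\omega_{0,3}$ and $\omega_{1,1}$ [BBCCN].

### 1.4 Method

We realize $c^{r,s}$ as a virtual class attached to a superpotential $W(A,B,C)$. We then insert extra points at which the fields are constrained to lie on a component of $\{W=0\}$. This deforms $\Omega$ to a semisimple CohFT, which we identify with topological recursion on an explicit curve. Finally we let the deformation tend to zero.

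Several ideas are adapted from earlier work:

* deforming and applying Teleman's theorem, from [PPZ, CGG];
* the conjugate-gradient perturbation, from Witten [Wi];
* the extra points, from the Koszul insertions of Polishchuk–Vaintrob [PV];
* expressing a virtual class as a limit of Chern classes, from Guéré [Gu];
* colliding marked points, from [RR, Zh].

The properties of the virtual class that we need are all proved here.

## 2. The virtual class

### 2.1 A topological construction

A *datum* over a Deligne–Mumford stack $S$ consists of a linear map $\iota:U\to J$ of complex vector bundles, a continuous fibrewise polynomial function $\Phi:J\to\mathbb C$, and a closed subset $\Lambda\subset J$, such that:

1. $\Phi\circ\iota=0$ and $\Phi|_\Lambda=0$;
2. if $\varphi\in U$ is nonzero and $\iota\varphi\in\Lambda$, then the fibrewise differential $d\Phi_{\iota\varphi}$ is nonzero.

Choose a norm on $U$. Choose a continuous map $v:U\to J$ over $S$ with $\operatorname{Re}d\Phi_{\iota\varphi}(v(\varphi))>0$ for all unit vectors $\varphi\in\iota^{-1}\Lambda$. The conjugate gradient is one such map.

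For a sufficiently small positive function $\delta$ on $S$, the map $\iota+\delta v$ sends the unit sphere bundle into $J\setminus\Lambda$. Indeed, near $\iota^{-1}\Lambda$ it makes $\operatorname{Re}\Phi$ positive, and elsewhere we use that $\Lambda$ is closed. For $\alpha\in H^*(J,J\setminus\Lambda)$, define $I(\alpha)\in H^*(S)$ by the Thom isomorphism:
$$(\iota+\delta v)^*\alpha=I(\alpha)\cdot\mathrm{Th}(U).$$
The choices of norm and of $v$ can be interpolated, so $I$ does not depend on them. Writing $\mathrm{eu}$ for the Euler class, we have the following properties.

* **(V1)** $I$ commutes with base change and with enlarging $\Lambda$. It is constant in continuous families of data.
* **(V2)** $I$ is multiplicative for direct sums of data.
* **(V3)** Replacing $U$ by a subbundle $U'$ multiplies $I$ by $\mathrm{eu}(U/U')$. In particular, $\mathrm{eu}(U)I(\alpha)$ is the restriction of $\alpha$ to the zero section.
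* **(V4)** If $\Phi$, $\Lambda$ and $\alpha$ are pulled back from a quotient of $J$, we may replace $J$ by that quotient.
* **(V5)** Let $i:J'\subset J$ be a subbundle containing $\Lambda$, with $U\to J/J'$ surjective. If $(\iota^{-1}J',J',\Phi|_{J'},\Lambda)$ is a datum with map $I'$, then $I(i_*\alpha)=I'(\alpha)$.

The first four follow directly from the properties of Thom classes. For (V5), split off $J/J'$ from both $U$ and $J$ and choose $v$ with values in $J'$. Then $\iota+\delta v$ is the product of the map defining $I'$ with the identity of $J/J'$.

### 2.2 Superpotentials

Give the variables $A,B,C$ weights $1,-1,s$. Call a polynomial $W=G(A,C)+B\,H(A,C)$ of weight $r$ *nondegenerate* if $H=dG=0$ only at $A=C=0$. Equivalently, the origin is the only critical point of $W$ with $B=0$.

Restricting to $A=0$ shows that $W$ must then contain a monomial $C^j$, $AC^j$ or $BC^j$. For coprime $r$ and $s$, this forces $r\equiv\pm1\pmod s$, which explains the condition of [BBCCN] geometrically.

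Put $m=a$ if $\epsilon=1$ and $m=a-1$ if $\epsilon=-1$, so that $m\ge1$. Put $h_j=C-jA^s$. We use two nondegenerate polynomials:

| | $\epsilon=1$ | $\epsilon=-1$ |
|---|---|---|
| $W$ | $A\,h_1\cdots h_m$ | $(BC+A^{s-1})\,h_1\cdots h_m$ |
| $W_0$ | $AC^a+BA^{r+1}$ | $BC^a+CA^{r-s}$ |

### 2.3 Spin curves with extra points

Besides the markings $p_i$, allow *extra points* of types $1,\dots,m$, and also of type $0$ if $\epsilon=-1$. They are smooth points distinct from the $p_i$, but they may coincide with one another.

Let $D_j$ be the divisor of the $d_j$ points of type $j$. Put $|d|=\sum_{j\ge0}d_j$, $D=D_1+\dots+D_m$ and $\omega_{\log}=\omega(\sum p_i+D_0+D)$. Take a root $N^r\cong\omega_{\log}(-\sum k_ip_i-aD_0)$ and set
$$A=N,\qquad B=N^{-1}\Big(-\sum p_i-D_0\Big),\qquad C=N^s\Big(\sum\lfloor sk_i/r\rfloor p_i+D_0\Big).$$
Write $\mathcal L=A\oplus B\oplus C$. An isolated point of type $0$ is the same as a marking with label $q=1$.

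There is a natural map $A^s\to C$. A monomial $A^iB^jC^l$ of weight $r$ is a twist of $\omega_{\log}$. The twist at a marking is by minus the positive integer $(ik+j(r-k)+lq)/r$, and likewise along $D_0$. Hence $W$ defines a polynomial map $\mathcal L\to\omega(D)$.

Consider a family $\pi:X\to S$ with $H^0(B)=0$ on all fibres. This holds when $\omega_{\log}$ is ample, since $B$ then has negative degree on every component. Let $Z$ and $Y\ge D+(\deg W)Z$ be effective relative Cartier divisors avoiding the nodes, with $H^1(\mathcal L(Z))=0$ on all fibres. Define
$$U=\pi_*\mathcal L(Z),\qquad J=\pi_*\big(\mathcal L(Z)/\mathcal L(-Y)\big)\ \supset\ J_0=\pi_*\big(\mathcal L/\mathcal L(-Y)\big).$$
Let $\iota$ be restriction. Let $\Phi(\varphi)$ be the sum of the residues of $W(\varphi)$ along $Y$; by the choice of $Y$, this is independent of the local lift of $\varphi$. Let $\Lambda\subset J_0$ be the zero set of
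$$h=(h_j|_{D_j})_j:\ J_0\longrightarrow\bigoplus_{j=1}^m\pi_*(C|_{D_j}).$$
Let $[\Lambda]\in H^*(J,J\setminus\Lambda)$ be the pushforward of $h^*\mathrm{Th}$.

**Lemma 2.1.** This is a datum.

*Proof.* The residue theorem gives $\Phi\circ\iota=0$. For $\varphi\in\Lambda$, the section $W(\varphi)$ of $\omega(D)$ vanishes on $D$, because $h_1\cdots h_m$ divides $W$. So $\Phi|_\Lambda=0$.

Suppose $\iota\varphi\in\Lambda$ and $d\Phi_{\iota\varphi}=0$. Then $\varphi\in H^0(\mathcal L)$, so its $B$-component vanishes. Moreover, $\nabla W(\varphi)$ pairs to zero residue with every local section of $\mathcal L(Z)$. Therefore
$$\nabla W(\varphi)\in H^0(\omega\otimes\mathcal L^\vee(-Z))=H^1(\mathcal L(Z))^\vee=0.$$
Nondegeneracy of $W$ gives $\varphi=0$. ∎

Define
$$c=(-1)^{\chi(A)}I([\Lambda]).$$
It is independent of $Y$ by (V4). It is independent of $Z$ by (V5), comparing two choices with their sum. Riemann–Roch gives
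$$\deg c=\mathfrak d+|d|-\frac{s|d|-d_0}{r}.\tag{1}$$

Suppose $\omega_{\log}$ is ample and the coarse curve is defined over an affine base. Then $Z$ exists. Indeed, $\omega_{\log}^2$ is trivial along the nodes and markings. By Serre vanishing, a power of this trivialization extends to a global section. Every component contains a node or a marking, so a multiple of the zero divisor of this section serves as $Z$. If the extra points are distinct, $Z$ can avoid them too.

The stacks of curves used below are quotients of smooth quasi-projective varieties by linearized actions of general linear groups. By Totaro's approximation [To] and Jouanolou's trick, their cohomology in any bounded range of degrees is computed on smooth affine varieties mapping to them. So, by (V1), $c$ is defined on the corresponding spin stacks. We put
$$\Omega_{g,n|d}(v_{q_1},\dots,v_{q_n})=r^{1-g}p_*c.$$
Unless stated otherwise, this is a class on $\overline{\mathcal M}_{g,n+|d|}$.

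**Proposition 2.2.** Theorem 1(a) holds, and $c=c^{r,s}_{g,\mathbf q}$ when $d=0$.

*Proof.* When $d=0$, Lemma 2.1 holds for every nondegenerate polynomial. These form a Zariski open subset of a vector space, which is connected. By (V1) we may therefore use $W_0$.

The action of $\mathbb C^*$ with weights $(\lambda_A,\lambda_B,\lambda_C)$ preserves $W_0$, and hence the datum. The Borel construction lifts $I([\Lambda])$ to an equivariant class, which is a polynomial in $t$. By (V3) this class equals $\mathrm{eu}(J/J_0)/\mathrm{eu}(U)$. The complex $[U\to J/J_0]$ represents $R\pi_*\mathcal L$, so the ratio is $\mathcal C(t)$. ∎

## 3. The deformed CohFT

**Lemma 3.1 (gluing).** Consider a family with $\omega_{\log}$ ample and a distinguished node. On it,
$$\Omega=\sum_{q=1}^{r-1}\widetilde\Omega(\dots,v_q,v_{r-q}),$$
where $\widetilde\Omega$ is the class of the normalization $\widetilde X$ at that node. For a separating node, $\widetilde\Omega$ is the product of the classes of the two sides.

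*Proof.* A root on $X$ consists of a monodromy $k\in\mathbb Z/r$ at the node, a root on $\widetilde X$, and one of $r$ gluings $\xi$ [Ch1]. Thus
$$p_*c=\sum_k\tilde p_*\sum_\xi c_{k,\xi}.$$
If $k\ne0$, the pushforwards of $A,B,C$ to the coarse curve are those of the corresponding bundles on $\widetilde X$, with two new markings of monodromies $k$ and $r-k$. So the data for $X$ and $\widetilde X$ coincide. The sum over $\xi$ gives a factor $r$, which is absorbed by the normalization $r^{1-g}$. In the separating case we also use (V2).

It remains to prove $\sum_\xi c_{0,\xi}=0$. After a finite étale base change, trivialize $N$ at the two branches. We can do this so that the residues of $W(\varphi)$ there are $W(u')$ and $-W(u'')$, where $u',u''\in\mathbb C^3$ are the values of $\varphi$. The gluings are the graphs
$$\Gamma_\xi=\{(A'',B'',C'')=(\xi A',\xi^{-1}B',\xi^sC')\},\qquad\xi^r=1.$$
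They lie in the hypersurface $\Sigma=\{W(u')=W(u'')\}\subset\mathbb C^6$.

Since $H^0(\widetilde X,B)=0$, the proof of Lemma 2.1 shows that
$$\big(H^0(\widetilde X,\mathcal L(Z)),\ \ J\oplus\mathbb C^6,\ \ \Phi+W(u')-W(u''),\ \ \Lambda\times\Sigma\big)$$
is a datum. By (V1), (V4) and (V5), it sends $[\Lambda]\times[\Gamma_\xi]$ to $(-1)^{\chi(A)}c_{0,\xi}$. So it suffices to show that $\sum_\xi[\Gamma_\xi]=0$ in the Chow group $A_3(\Sigma)$.

Let $P_\xi=\{A''=\xi A',\ C''=\xi^sC'\}\cong\mathbb C^4$. If $\epsilon=1$, then $P_\xi\subset\Sigma$ and $\Gamma_\xi$ is a principal divisor in $P_\xi$, so we are done.

Let $\epsilon=-1$. Every fourfold in $\mathbb C^6$ has zero intersection class with $\Sigma$, because $A_4(\mathbb C^6)=0$. On $P_\xi$, the equation of $\Sigma$ is $(B'-\xi B'')\prod_{j=0}^mh_j(u')$. Hence
$$[\Gamma_\xi]=-\sum_{j=0}^m[L_{j,\xi}],$$
where $L_{j,\xi}$ is the divisor $A''=\xi A'$ in $P'_j=\{h_j(u')=h_j(u'')=0\}\cong\mathbb C^4$.

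For $j\ge1$ we have $P'_j\subset\Sigma$, so $[L_{j,\xi}]=0$. On $P'_0$ the equation of $\Sigma$ is a nonzero multiple of $A'^r-A''^r$, so $\sum_\xi[L_{0,\xi}]=0$. (This last step is the mechanism of Ramond vanishing in [Po].) ∎

**Lemma 3.2.** If $2g-2+n+|d|>0$, then $\Omega_{g,n+1|d}(\dots,v_s)=-\frac1r\psi_{n+1}\,\pi^*\Omega_{g,n|d}(\dots)$.

*Proof.* The label $s$ has $k=1$, so the new point $p_{n+1}$ can be forgotten from the spin curve [JKV]. Under this forgetful map, the direct images of $A$, $B'=B(p_{n+1})$ and $C$ on the stabilized coarse curve are those of the old $A,B,C$, and there are no higher direct images.

Choose $Z$ on the stabilized curve avoiding all special points, and take $Y=D+(\deg W)Z$. The datum of $A\oplus B'\oplus C$ is then the pullback of the old datum, and so is its class.

Now compute instead with a large $Z$ avoiding $p_{n+1}$. Passing from $B'$ to $B$ leaves $J$, $\Phi$ and $\Lambda$ unchanged. It replaces $U$ by a subbundle with quotient $N^{-1}|_{p_{n+1}}$. This line bundle has first Chern class $-\psi_{n+1}/r$, and (V3) finishes the proof. ∎

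With $d=0$, these lemmas prove Theorem 1(b).

Introduce parameters $Q=(Q_0,\dots,Q_m)$, with $Q_0=0$ if $\epsilon=1$. Let $\pi_d$ forget the extra points, and put
$$\Omega^Q_{g,n}=\sum_d\frac{Q^d}{d!}\,\pi_{d*}\Omega_{g,n|d}.$$
By (1), the term indexed by $d$ has degree $\mathfrak d-(s|d|-d_0)/r$, so the sum is finite. By Lemma 3.1, $\Omega^Q$ is a CohFT on $(V,\eta)$. It is polynomial in $Q$, and $\Omega^0=\Omega$. Set
$$E=-s\,v_s-\frac{Q_0}{r}\,v_1,\qquad \mu v_q=\Big(\frac qr-\frac12\Big)v_q.$$
By Lemma 3.2, inserting $E$ and forgetting that point multiplies the coefficient of $Q^d$ by
$$\frac{s(2g-2+n+|d|)-d_0}{r}.\tag{2}$$
Let $\deg$ denote the operator multiplying a class by its complex degree. Combining (1) and (2) gives
$$\deg\Omega^Q_{g,n}+\pi_*\Omega^Q_{g,n+1}(\dots,E)=\tfrac32(2g-2+n)\,\Omega^Q_{g,n}+\sum_{j=1}^n\Omega^Q_{g,n}\circ\mu_j,\tag{3}$$
where $\mu_j$ acts on the $j$-th argument. Let $M$ be quantum multiplication by $E$ in $\Omega^Q$.

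## 4. Genus zero

Define a deformation of the $(r,s)$ curve by
$$w=z^s-Q_0z,\qquad x=z^\epsilon\,w^{a-m}\prod_{j=1}^m(w+Q_j),\qquad y=w/x.\tag{4}$$
Here $x$ is a monic polynomial of degree $r$.

**Lemma 4.1.** For generic $Q$, the polynomial $x$ has simple zeros and simple critical points $z_i$. The critical values $x_i$ are distinct and nonzero, and $dw(z_i)\ne0$.

*Proof.* By inspection, generically the zeros are simple and $x'(0)\neq0$. Since $x'/x$ is $\epsilon/z$ plus a multiple of $w'$, we get $w'\ne0$ at critical points. There $\partial_{Q_1}(x'/x)=-w'/(w+Q_1)^2\ne0$, so Sard's theorem makes the critical points generically simple.

Finally, $\partial_{Q_1}\log x_i=1/(w(z_i)+Q_1)$. If $x_i=x_j$ on an open set of parameters, then $w(z_i)=w(z_j)$, and (4) gives $z_i=z_j$. ∎

### 4.1 One-point invariants

Consider genus zero, one marking $p_1$, and $|d|\ge2$. Put
$$\rho=\frac{s(|d|-1)-d_0}{r}>0,\qquad\theta=\frac{|d|-1-ad_0}{r}.$$
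A root exists exactly when the label $q$ satisfies $\rho=\ell+q/r$ with $\ell\in\mathbb Z_{\ge0}$. Smooth curves of this kind, with the extra points allowed to collide, form the stack $[\mathbb A^{|d|-1}/\mathbb G_m]$. Its cohomology is $\mathbb C[\psi]$, where $\psi=\psi_1$.

**Lemma 4.2.** On $[\mathbb A^{|d|-1}/\mathbb G_m]$ we have $\Omega_{0,1|d}(v_q)=I_d\,\psi^{|d|-2-\ell}$, where
$$I_d=-(-1)^{d_0}\frac{\Gamma(\theta+d_0)}{\Gamma(\theta+1)}\,\frac{\Gamma(q/r)}{\Gamma(\rho+1)}\prod_{j=1}^m d_j!\binom{\rho}{d_j}.$$

*Proof.* Restrict to the fixed curve, with coordinate $\zeta$, all extra points at $0$, and $p_1=\infty$. Take $Z$ supported at $0$.

Suppose $L^r=\omega_{\log}^{r\tau}(-r\alpha[\infty]-r\beta[0])$. For $j\in\alpha+\mathbb Z$, the section $\zeta^{-j}(d\zeta/\zeta)^\tau$ of $L$ has weight $j\psi$. It is regular at $\infty$ when $j\ge\alpha$, and at $0$ when $j\le\theta_L:=\tau(|d|-1)-\beta$. Hence
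$$\mathrm{eu}(R\pi_*L)=\psi^{\chi(L)}\,\frac{\Gamma(\theta_L+1)}{\Gamma(\alpha)},\qquad\chi(L)=\theta_L-\alpha+1.$$
For $A,B,C$, the pairs $(\alpha,\theta_L)$ are $(k/r,\theta)$, $(1-k/r,-\theta-d_0)$ and $(q/r,\rho)$. The weights on $C|_{D_j}$ are $\rho\psi,\dots,(\rho-d_j+1)\psi$.

No weight is zero, so (V3) gives
$$I_d=(-1)^{\chi(A)}\frac{\Gamma(k/r)\,\Gamma(1-k/r)\,\Gamma(q/r)}{\Gamma(\theta+1)\,\Gamma(1-\theta-d_0)\,\Gamma(\rho+1)}\prod_{j=1}^m d_j!\binom\rho{d_j}.$$
The reflection formula turns this into the stated expression. ∎

**Lemma 4.3.** $\displaystyle\int_{\overline{\mathcal M}_{0,1+|d|}}\Omega_{0,1|d}(v_q)\,\psi^\ell=I_d$.

*Proof.* Use Hassett's spaces [Ha], giving $p_1$ weight $1$. Decrease the weights of the extra points generically, from $1$ to approximately $1/(|d|-\frac12)$. The last space is $\mathbb P^{|d|-2}\subset[\mathbb A^{|d|-1}/\mathbb G_m]$. On it $\psi$ is the hyperplane class, so the integral there is $I_d$. We show that crossing a wall does not change the integral.

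At a wall, a proper subset $K$ of the extra points, with $|K|\ge2$, has total weight $1$. Let $\mathcal M^+$ and $\mathcal M^-$ be the spaces before and after the wall. Let $\mathfrak X$ be the smooth stack of curves for which $\omega_{\log}$ is ample, the weighted log canonical divisor at the wall is nef, and coincident points have total weight at most $1$. It contains both $\mathcal M^\pm$ as open substacks.

The complement of $\mathcal M^-$ is the divisor
$$i:\ \Delta=F\times[\mathbb A^{|K|-1}/\mathbb G_m]\longrightarrow\mathfrak X$$
of curves with a tail carrying $K$. Here $F$ parametrizes the rest of the curve. Contracting the tail gives a retraction $\varrho:\mathfrak X\to\mathcal M^-$. By the Gysin sequence,
$$\Omega-\varrho^*(\Omega|_{\mathcal M^-})=i_*\beta,\qquad\beta\in H^*(F)[\psi'],$$
where $\psi'$ is the cotangent class of the tail at the node.

Restrict this identity to $\Delta$. By Lemmas 3.1 and 4.2, the left side has degree at most $|K|-2$ in $\psi'$. The right side is $-(\psi'+\psi'')\beta$, with $\psi''\in H^2(F)$. So $\beta$ has degree at most $|K|-3$ in $\psi'$.

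Since $\Delta\cap\mathcal M^+=F\times\mathbb P^{|K|-2}$, the class $(i_*\beta)|_{\mathcal M^+}$ pushes forward to zero on $\mathcal M^-$. Finally, $\mathcal M^+\to\mathcal M^-$ is birational and $\psi=\varrho^*\psi$. ∎

### 4.2 Identification of $M$

Let $\langle\!\langle\cdots\rangle\!\rangle$ denote the genus-zero descendant integrals of $\Omega_{0,n|d}$ on $\overline{\mathcal M}_{0,n+|d|}$, summed with weights $Q^d/d!$. Define $\mathcal S=\mathrm{Id}+O(1/u)$ by
$$\eta(v,\mathcal Sv')=\eta(v,v')+\sum_{\ell\ge0}u^{-\ell-1}\langle\!\langle\psi^\ell v,v'\rangle\!\rangle.$$
By (1) and (2),
$$\langle\!\langle\psi^\ell v_q,v_{q'},E\rangle\!\rangle=\Big(\ell+\frac{q+q'}r\Big)\langle\!\langle\psi^\ell v_q,v_{q'}\rangle\!\rangle.$$
Here and below, the terms on $\overline{\mathcal M}_{0,3}$ in which $v_s$ cannot be forgotten vanish by (1).

By Lemma 3.1 and the genus-zero topological recursion relation, the left side equals $\langle\!\langle\psi^{\ell-1}v_q,Mv_{q'}\rangle\!\rangle$, or $\eta(v_q,Mv_{q'})$ if $\ell=0$. Equivalently,
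$$\nabla(\mathcal Sv)=\mathcal S(M-u\mu)v,\qquad\nabla:=-u^2\partial_u-u\mu.\tag{5}$$

We now construct the same structure from the curve (4). Write $\operatorname{res}$ for the coefficient of $dz/z$ in the expansion at infinity. For a polynomial one-form $\alpha$, define $\Pi(\alpha)\in V(\!(1/u)\!)$ by
$$\eta(v_q,\Pi(\alpha))=\operatorname{res}(\gamma_q\alpha),\qquad\gamma_q=\sum_{\ell\in\mathbb Z}u^{-\ell-1}\frac{\Gamma(q/r)}{\Gamma(\ell+1+q/r)}\,x^{\ell+q/r}.$$

**Lemma 4.4.** $\mathcal SE=-\Pi(dw)$.

*Proof.* Let $\rho=\ell+q/r$. Expand
$$x^\rho\,dw=\sum_{d_1,\dots,d_m}\ \prod_{j\ge1}\binom\rho{d_j}Q_j^{d_j}\cdot z^{\epsilon\rho}w^{\nu-1}dw,\qquad\nu=a\rho+1-\sum_{j\ge1}d_j.$$
Integration by parts replaces $z^{\epsilon\rho}w^{\nu-1}dw$ by $-(\epsilon\rho/\nu)\,z^{\epsilon\rho}w^\nu\,dz/z$. Now expand $w^\nu$ in $Q_0$.

The term $Q^d$ contributes to the residue exactly when $r\rho=s(|d|-1)-d_0$. In that case $\nu=-\theta$ if $\epsilon=1$, and $\nu=\theta+d_0$ if $\epsilon=-1$. In both cases we obtain
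$$\operatorname{res}(x^\rho dw)=\rho\sum_{s(|d|-1)-d_0=r\rho}\frac{Q^d}{d!}\,(-1)^{d_0}\frac{\Gamma(\theta+d_0)}{\Gamma(\theta+1)}\prod_{j\ge1}d_j!\binom\rho{d_j}.$$
For $\ell\ge0$, (2) and Lemma 4.3 give $\langle\!\langle\psi^\ell v_q,E\rangle\!\rangle=\rho\sum I_d\,Q^d/d!$, which matches.

For $\ell<0$, only $d=0$ and $|d|=d_0=1$ contribute. They give $s$ at $\rho=-s/r$ and $Q_0/r$ at $\rho=-1/r$. These are the values of $-\eta(v_q,E)$. ∎

Put $\phi(v_q)=\phi_q=\frac1q\,d(x^{q/r})_+$, where $+$ denotes the polynomial part. The $\phi_q$ form a basis of the polynomial one-forms of degree at most $r-2$. Since $\phi_q=\frac1rx^{q/r-1}dx+O(dz/z^2)$, we have
$$\mathcal S':=\Pi\circ\phi=\mathrm{Id}+O(1/u),\qquad\operatorname{res}\frac{\phi_q\phi_{q'}}{dx}=\frac1r\,\delta_{q+q',r}.\tag{6}$$

**Proposition 4.5.** For generic $Q$, we have $\phi(E)=-dw$ and
$$(x+u/2)\,\phi(v)\equiv\phi\big((M-u\mu)v\big)\quad\bmod\ (u\,d+dx)\,\mathbb C[u,z].\tag{7}$$

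*Proof.* The form $dw$ has degree at most $r-2$, so it lies in $\phi(V)$. Comparing leading terms in Lemma 4.4 gives $\phi(E)=-dw$, and hence $\mathcal SE=\mathcal S'E$.

The identities $u\partial_x\gamma_q=\gamma_q$ and $(u\partial_u+x\partial_x)\gamma_q=(q/r-1)\gamma_q$ show that $\Pi$ kills $(u\,d+dx)\mathbb C[u,z]$. They also show that $\nabla\Pi(\alpha)=\Pi((x+u/2)\alpha)$ for $\alpha$ independent of $u$.

Division by $x'$ reduces any polynomial form to a $\mathbb C[u]$-combination of the $\phi_q$. So $(x+u/2)\phi(v)\equiv\phi(P(u)v)$ for a polynomial matrix $P$, and $\nabla\mathcal S'v=\mathcal S'Pv$. By (6), $P=M'-u\mu$ with $M'$ constant. Setting $u=0$ identifies $M'$ with multiplication by $x$ on $\mathbb C[z]\,dz/(dx)$. By Lemma 4.1, $E$ is a cyclic vector for $M'$.

The $\mathbb C[u]$-modules $\mathcal SV[u]$ and $\mathcal S'V[u]$ are stable under $\nabla$, by (5) and the above. Their intersection $\mathcal K$ contains $\mathcal S'E$. By cyclicity, $\mathcal K$ surjects onto $\mathcal S'V[u]$ modulo $u$.

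Hence $\mathcal S'V[u]/\mathcal K$ is finite-dimensional, and $u$ acts on it invertibly. On this quotient $[\nabla,u^{-1}]=1$, so taking traces shows that the quotient is zero. Thus $\mathcal S^{-1}\mathcal S'$ is polynomial in $u$. It is also $\mathrm{Id}+O(1/u)$. Therefore $\mathcal S=\mathcal S'$ and $M=M'$. ∎

In particular, $M$ has the distinct nonzero eigenvalues $x_i$. Hence the quantum product of $\Omega^Q$ is unital and semisimple.

## 5. All genera

**Theorem 3.** For generic $Q$, the Eynard–Orantin correlators of the curve (4), with $\omega_{0,1}=-y\,dx$ and the standard $\omega_{0,2}$, are
$$\omega^Q_{g,n}=r^{g-1}\sum_{\mathbf q,\boldsymbol\ell}\int_{\overline{\mathcal M}_{g,n}}\Omega^Q_{g,n}(v_{q_1},\dots,v_{q_n})\prod_j\psi_j^{\ell_j}\ \bigotimes_j d\Big(-\frac d{dx}\Big)^{\ell_j}\frac{r\,\phi_{r-q_j}}{dx}.\tag{8}$$

### 5.1 Two cited theorems

Take an orthonormal basis $e_i$ of $V$. Take linear maps $f_i(\cdot\,;u):V\to\mathbb C[[u]]$ with $f_i(v;0)=\eta(e_i,v)$, and invertible series $\tau_i(u)=\tau_i(0)\exp(-\sum_{k\ge1}a_{ik}u^k)$. The *Givental sum* of $(f,\tau)$ is the usual sum over stable graphs with vertices coloured by the indices $i$, with the following factors:

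* at a vertex of type $(g,n)$, the class $K_i=\tau_i(0)^{-\kappa_0}\exp\sum_ka_{ik}\kappa_k$, where $\kappa_0=2g-2+n$;
* at a leg, $f_i(v;\psi)$;
* at an edge, $\big(\delta_{ij}-\sum_lf_i(e_l;\psi)f_j(e_l;\psi')\big)/(\psi+\psi')$.

**Teleman's theorem** ([Te]; see [CGG] for its use without a flat unit). For $n\ge1$, every semisimple CohFT is a Givental sum, with $e_i\bullet e_j=\delta_{ij}\,e_i/\tau_i(0)$.

Near a critical point $z_i$, write $x=x_i+\zeta_i^2/2$. For a one-form $\alpha$, let
$$\langle\alpha\rangle_i=(2\pi u)^{-1/2}\int e^{-\zeta_i^2/2u}\,\alpha$$
be the formal Gaussian integral. Let $\xi_j$ be the rational function that vanishes at infinity and whose only pole is at $z_j$, with principal part $-1/\zeta_j$.

**Eynard's formula** ([Ey, DOSS]). Suppose $x$ is a polynomial with simple critical points, at which $dy$ is regular and nonzero. Let $\Omega^{\rm TR}$ be the Givental sum with
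$$f_i(e_j)=-u\langle d\xi_j\rangle_i=-\langle\xi_j\,dx\rangle_i,\qquad \tau_i=\langle dy\rangle_i.$$
Then
$$\omega_{g,n}=\sum_{\mathbf i,\boldsymbol\ell}\int\Omega^{\rm TR}_{g,n}(e_{i_1},\dots,e_{i_n})\prod_j\psi_j^{\ell_j}\ \bigotimes_jd\Big(-\frac d{dx}\Big)^{\ell_j}\xi_{i_j}.$$

### 5.2 Proof of Theorem 3

Write $\Omega^Q$ as a Givental sum, with $Me_i=x_ie_i$. We claim that
$$(u^2\partial_u+x_i)f_i(v)=f_i\big((M+u\mu)v\big),\qquad\big(u^2\partial_u+\tfrac32u+x_i\big)\tau_i=f_i(E).\tag{9}$$
These are Teleman's homogeneity equations. We derive them to fix conventions.

Restrict (3) to $\mathcal M_{g,n}$. Two kinds of graph contribute to the pushforward: the one-vertex graph, and the graphs in which $E$ lies on a bubble with one marking. Use $\kappa_k=\pi^*\kappa_k+\psi_{n+1}^k$ and the string equation. For arguments $b_1,\dots,b_n\in V$, the result is
$$\sum_iK_i\Big[\sum_jP_i(b_j;\psi_j)\prod_{l\ne j}f_i(b_l;\psi_l)+\sum_{k\ge0}\nu_{ik}\kappa_k\prod_lf_i(b_l;\psi_l)\Big]=0,$$
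where
$$P_i(v;u)=u\partial_uf_i(v)+\frac{x_if_i(v)-f_i(Mv)}u-f_i(\mu v),$$
$$\sum_k\nu_{ik}u^k=\frac{f_i(E)/\tau_i-x_i}u-u\partial_u\log\tau_i-\frac32.$$

Fix $i$, and choose $b(u)\in V[[u]]$ with $f_j(b(u);u)=\delta_{ij}$. Take $n=3$ and arguments $v$, $b(\psi_2)$, $b(\psi_3)$. With $\sigma(u)=P_i(b(u);u)$, we get
$$P_i(v;\psi_1)+f_i(v;\psi_1)\Big(\sigma(\psi_2)+\sigma(\psi_3)+\sum_k\nu_{ik}\kappa_k\Big)=0.$$
The classes $\psi_j$ and $\kappa_k$ for $k\ge1$ are algebraically independent on $\mathcal M_{g,3}$, in a range of degrees that grows with $g$ [Lo]. Also, $\kappa_0=2g+1$ varies with $g$. So all $\nu_{ik}$ vanish and $\sigma$ is constant. Taking $v=b(\psi_1)$ gives $3\sigma=0$, and then $P_i=0$. This proves (9).

The equations (9) determine $(f,\tau)$ from $f_i(\cdot\,;0)$. Indeed, suppose two solutions $f_i$ first differ at order $k\ge1$. The difference at that order is a multiple of $\eta(e_i,\cdot)$, because the $x_i$ are distinct. Evaluate the next order on $e_i$ and use $\eta(e_i,\mu e_i)=0$; this shows that $k$ times the multiple is zero. The equation for $\tau_i$ has a unique solution because $x_i\ne0$.

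Gaussian integrals satisfy
$$(u^2\partial_u+x_i)\langle\alpha\rangle_i=\langle(x-u/2)\alpha\rangle_i,\qquad\langle u\,dF\rangle_i=\langle F\,dx\rangle_i.$$
Use these identities, (7) with $u$ replaced by $-u$, and $d(xy)=dw=-\phi(E)$. They show that
$$f_i(v)=\sqrt r\,\langle\phi(v)\rangle_i,\qquad\tau_i=-\sqrt r\,\langle dy\rangle_i$$
solve (9). By (6) and the residue theorem, the functionals $f_i(\cdot\,;0)$ are orthonormal. They are eigenvectors for $M$, so they equal $\eta(e_i,\cdot)$ for a suitable choice of the signs of the $\zeta_i$. Hence these $(f,\tau)$ are the data of $\Omega^Q$.

Evaluating at the critical points gives $\phi(e_j)=-\xi_j\,dx/\sqrt r$. So the $f_i$ are those of Eynard's formula, and the $\tau_i$ differ from his by the factor $-\sqrt r$. Therefore
$$\Omega^{\rm TR}_{g,n}=(-\sqrt r)^{2g-2+n}\,\Omega^Q_{g,n},\qquad\sum_je_j\otimes\xi_j=-\sqrt r\sum_qv_q\otimes\frac{\phi_{r-q}}{dx}.$$
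Substituting into Eynard's formula gives (8). ∎

## 6. The limit $Q\to0$

Since $\Omega^Q$ is polynomial in $Q$, the right side of (8) converges as $Q\to0$, locally uniformly for nonzero arguments. At $Q=0$ we have $r\phi_{r-q}/dx=z^{-q}$. So the limit $\omega^0_{g,n}$ is the right side of Theorem 1(c), and its only poles are at the origin. It remains to show that $\omega^0_{g,n}=\omega^{r,s}_{g,n}$.

Fix nonzero spectator points $z_1,\dots,z_n$. For a subset $K$ of a fibre of $x$, put
$$\mathcal E_{g,n}(K)=\sum\prod_\alpha\omega_{g_\alpha,|K_\alpha|+|N_\alpha|}(K_\alpha,z_{N_\alpha}).$$
The sum runs over partitions of $K$ into nonempty blocks $K_\alpha$, distributions $(N_\alpha)$ of the spectators among the blocks, and genera with $\sum(g_\alpha+|K_\alpha|-1)=g$. Put
$$\mathcal P_{g,n}(x,\lambda)=\sum_K\lambda^{r-|K|}\Big(\frac x{dx}\Big)^{|K|}\mathcal E_{g,n}(K).$$
The stable correlators $\omega^{r,s}$ have poles only at the origin, and they satisfy the abstract loop equations [BBCCN]:

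> **(L)** For $2g-1+n>0$, the function $\mathcal P_{g,n}$ is holomorphic at $x=0$, and it contains $x^k\lambda^{r-i}$ only if $rk>s(i-1)$.

**These properties determine the correlators.** Let $\delta(z)$ be the difference between two solutions in the first $\omega_{g,n+1}$ where they disagree. At $\lambda=z^s$, the difference of the two functions $\mathcal P_{g,n}$ is $rz^{s(r-1)}\,\delta(z)\,x/dx$. By (L), it vanishes to order greater than $s(r-1)$. So $\delta$ is holomorphic on $\mathbb P^1$, and hence zero.

**The limit satisfies (L).** Fix a closed disc around $x=0$ that excludes all the $z_j^r$, and take $Q$ small and generic.

The function $\mathcal P^Q_{g,n}$ is holomorphic at each critical value. To see this, group the subsets $K$ by their intersection with the two sheets that meet there. Terms containing exactly one of the two sheets are regular by the linear loop equation. Terms containing both are regular by the quadratic loop equation [BEO].

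Near $x=0$ all sheets are unramified. Since $\omega_{0,1}=-w\,dx/x$, we can collect the factors $\omega_{0,1}$ and write
$$\mathcal P^Q_{g,n}=\sum_{K\ne\emptyset}x^{|K|}\,R_K(x)\prod_{z\notin K}\big(\lambda-w(z)\big),$$
with each $R_K$ holomorphic.

Over $x=0$, the function $w$ takes each value $-Q_j$, for $1\le j\le m$, on $s$ sheets. It takes the value $0$ on the remaining $b=r-ms$ sheets, where $b\in\{1,s-1\}$. In each term, every sheet contributes either a factor $x$ or a factor $\lambda-w(z)$. So the constant term in $x$ vanishes, and the coefficient of $x^k$ is divisible by
$$\lambda^{\max(b-k,0)}\prod_{j=1}^m(\lambda+Q_j)^{\max(s-k,0)}.$$

As $Q\to0$, the function $\mathcal P^Q_{g,n}$ converges uniformly on the boundary of the disc, and hence inside it. So $\mathcal P^0_{g,n}$ is holomorphic, and it contains $x^k\lambda^{r-i}$ only if
$$k\ge1\qquad\text{and}\qquad i\le\min(b,k)+m\min(s,k).$$
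This implies (L) in each of the three possible cases:

* If $k\ge s$, then $s(i-1)<sr\le rk$.
* If $k<s$ and $b=1$, then $s(i-1)\le smk=rk-k<rk$.
* If $k<s$ and $b=s-1$, then $s(i-1)\le s(m+1)k-s=rk+k-s<rk$.

This proves Theorem 1(c). ∎

**Proof of Corollary 2.** The first assertion follows from Theorem 1(c) and the equivalence between the recursion and the Airy structure [BBCCN].

By [ABDKS], the correlators of topological recursion on a rational curve with simple ramification give a KP tau function when expanded at any regular point. Apply this to $\omega^Q_{g,n}$ at $z=\infty$. The expansion coefficients converge as $Q\to0$, so the Hirota equations hold in the limit. The limit does not depend on the times $t_{jr}$, so it is an $r$-KdV tau function. ∎
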